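\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{THEOREM}
\newtheorem{lem}{LEMMA}[section]
\newtheorem{pro}[lem]{PROPOSITION}
\newtheorem{rem}[lem]{REMARK}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\no{\noindent}
\def\fin{\hfill\rule{2.5mm}{2.5mm}\medskip}

\begin{document}

\title{The critical exponent for the focusing semilinear wave equation without sign conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation $\partial_t^2u=\Delta u+|u|^{p-1}u$ in dimension $N\ge2$, with compactly supported data of finite energy. If $1<p\le\frac{N+1}{N-1}$, we prove that every nonzero solution blows up in finite time, whatever its size, sign or energy. In three dimensions this range is optimal: nonzero global solutions exist for every $p>2$. Thus John's blow-up theorem for $|u|^p$ holds for $|u|^{p-1}u$ with the exponent $2$ in place of $1+\sqrt2$. The blow-up proof carries the Lyapunov functional which Hamza and Zaag introduced in the super-conformal case to the sub-conformal case and to forward light cones.
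\end{abstract}

\section{Introduction}

We study the existence of global solutions for the focusing wave equation
\begin{equation}\label{eq}
\left\{\begin{array}{l}
\partial_t^2u=\Delta u+f(u),\qquad f(u)=|u|^{p-1}u,\\[1mm]
(u,\partial_tu)|_{t=0}=(u_0,u_1)\in H^1(\R^N)\times L^2(\R^N),
\end{array}\right.
\end{equation}
where $N\ge2$, $p>1$, $u$ is real-valued and $(u_0,u_1)$ has compact support.

When $(N-2)p\le N$, the map $f$ is Lipschitz from bounded sets of $H^1$ to $L^2$. Problem \eqref{eq} then has a unique maximal solution with $(u,\partial_tu)\in C([0,T_+),H^1\times L^2)$, which obeys finite speed of propagation. If $T_+<\infty$, its norm tends to infinity as $t\to T_+$, and we say that it blows up. Our question is the following: for which $p$ does \emph{every} nonzero solution blow up?

\medskip

For the nonlinearity $|u|^p$, this is a classical subject. John \cite{J} proved that, when $N=3$, all nonzero solutions with smooth compactly supported data blow up if $p<1+\sqrt2$, while small solutions are global if $p>1+\sqrt2$. Kato \cite{Ka} obtained blow-up in all dimensions for $p\le\frac{N+1}{N-1}$, under a condition on the integrals of the data. Strauss \cite{S2} conjectured that the threshold for small data is the positive root $p_0(N)$ of $(N-1)p^2-(N+1)p-2=0$. This was established in a long series of works, including \cite{G2,Si,Sc,GLS,YZ,Zh}.

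All these blow-up proofs use the fact that the source term is nonnegative. For equation \eqref{eq} they apply when the solution is known to keep one sign, which can be arranged for special data if $N\le3$. Blow-up for \eqref{eq} is also known by comparison with the ODE (Keller \cite{Ke}) and for negative energy (Levine \cite{L}); see also Balabane \cite{B} for examples with small data. Much is known about the behavior of solutions which do blow up, starting with Merle and Zaag \cite{MZ}; see the survey \cite{Z}. To our knowledge, however, the question above had no answer for \eqref{eq} in any dimension $N\ge2$. We prove the following two results.

\begin{theo}\label{t1}{\bf (Blow-up of all nonzero solutions).}
Let $N\ge2$ and $1<p\le\frac{N+1}{N-1}$. If $(u_0,u_1)\in H^1\times L^2$ has compact support and is not zero, then the solution of \eqref{eq} blows up in finite time.
\end{theo}

\begin{theo}\label{t2}{\bf (Global solutions below John's exponent).}
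Let $N=3$ and $2<p<3$. There exist nonzero, radial, compactly supported data in $H^1\times L^2$ for which the solution of \eqref{eq} is defined for all $t\ge0$ and belongs to $L^\infty(\R^3\times[0,\infty))$.
\end{theo}

\begin{rem}\rm
i) The small data theorem of \cite{J} applies to \eqref{eq} and gives nonzero global solutions for $N=3$ and $p>1+\sqrt2$. Hence, in three dimensions, all nonzero compactly supported solutions blow up if and only if $p\le2$. In particular, John's blow-up theorem is false for \eqref{eq} when $2<p<1+\sqrt2$.

ii) By reversibility, the solutions in Theorem \ref{t1} blow up in both time directions.

iii) We prove that the range of Theorem \ref{t1} is optimal only for $N=3$. For $N\ne3$, we make no claim on the interval $\frac{N+1}{N-1}<p\le p_0(N)$.
\end{rem}

To explain the proof of Theorem \ref{t1}, consider a global solution. After a scaling and a time translation, we may assume that
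\begin{equation}\label{H}
u\ \hbox{is defined for all } t\ge1,\qquad {\rm supp}\,u(t)\subset\{|x|\le t-\tfrac12\}.
\end{equation}
We use similarity variables in the \emph{forward} light cone:
\[
y=\frac xt,\qquad s=\log t,\qquad u(x,t)=t^{-\frac2{p-1}}w(y,s).
\]
On the unit ball $B$, the function $w$ satisfies
\begin{align}
\partial_s^2w={}&{\rm div}\big(\nabla w-(y\cdot\nabla w)y\big)+2\eta\,y\cdot\nabla w-\frac{2p+2}{(p-1)^2}w+f(w)\nonumber\\
&+\frac{p+3}{p-1}\partial_sw+2y\cdot\nabla\partial_sw,\qquad\qquad \eta=\frac{N-1}2-\frac2{p-1}.\label{eqw}
\end{align}
The value $\eta=0$ corresponds to the conformal exponent. Hamza and Zaag \cite{HZ} studied the case $\eta>0$ in backward cones. Their idea is to keep the energy of the conformal case, and to absorb the term $2\eta\,y\cdot\nabla w$ by means of a corrector and an exponential factor. With our orientation of $s$, their functional is
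\begin{align}
E_0(w)&=\int_B\Big(\frac12(\partial_sw)^2+\frac12|\nabla w|^2-\frac12(y\cdot\nabla w)^2+\frac{p+1}{(p-1)^2}w^2-\frac{|w|^{p+1}}{p+1}\Big)dy,\nonumber\\
F(w,s)&=e^{2\eta s}\Big(E_0(w)+\eta\int_Bw\,\partial_sw\,dy+\frac{\eta N}2\int_Bw^2dy\Big).\label{F}
\end{align}
They show that it is monotone and, by a blow-up criterion in the spirit of Antonini and Merle \cite{AM}, that it is nonnegative. This bounds the space-time integral of $|u|^{p+1}$ in the cone. In the original variables, $F$ is the dilation functional, which was also used by Killip, Stovall and Vi\c san \cite{KSV}.

Here $\eta<0$ and the cone is reversed. These two changes of sign compensate, and the same scheme gives an estimate for global solutions.

\begin{pro}\label{pro}{\bf (A nonnegative decreasing functional in the forward cone).}
Let $1<p\le\frac{N+1}{N-1}$ and assume \eqref{H}. For all $s\ge0$,
\begin{equation}\label{dF}
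\frac d{ds}F(w,s)=-\frac{|\eta|(p-1)}{p+1}e^{2\eta s}\int_B|w|^{p+1}dy\qquad\hbox{and}\qquad F(w,s)\ge0.
\end{equation}
Consequently,
\begin{equation}\label{st}
\int_1^\infty\!\!\int_{\R^N}|u|^{p+1}dx\,dt<\infty.
\end{equation}
\end{pro}

For a nonzero free wave with smooth compactly supported data, $\int|u|^{p+1}dx$ decays no faster than $t^{-(N-1)(p-1)/2}$. This power is not integrable in the range of Theorem \ref{t1}, the long range regime in which Glassey \cite{G1} found obstructions to scattering. We will show that \eqref{st} forces $u$ to be asymptotic to the zero free wave, and then to vanish. The solutions of Theorem \ref{t2} are trains of outgoing spherical pulses whose signs follow the Thue--Morse sequence.

\medskip

Section 2 contains the proof of Proposition \ref{pro}. We deduce Theorem \ref{t1} in Section 3. Section 4, which is independent of the others, proves Theorem \ref{t2}.

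\section{A decreasing functional for equation \eqref{eqw} and a blow-up criterion}

In Sections 2 and 3, we assume \eqref{H} and
\[
\gamma:=\frac{(N-1)(p-1)}2\in(0,1].
\]
Constants may depend on $u$. We write
\[
D(t)=\int\big(u_t^2+|\nabla u|^2\big)dx,\qquad P(t)=\int\frac{|u|^{p+1}}{p+1}dx,\qquad e=\frac{u_t^2+|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1}.
\]
Since $f(u)\in C([1,\infty),L^2)$, a mollification in $x$ justifies the local conservation laws
\begin{equation}\label{cl}
\partial_te={\rm div}(u_t\nabla u),\qquad
\partial_t(u_t\partial_ju)={\rm div}(\partial_ju\nabla u)+\partial_j(u_t^2-e),
\end{equation}
in the sense of distributions. In particular, the energy $\mathcal E=\frac12D-P$ and the momentum $\int u_t\nabla u$ are constant. Multiplying the equation by $u$, we also have
\begin{equation}\label{vir}
\frac12\frac{d^2}{dt^2}\int u^2=\int\big(u_t^2-|\nabla u|^2\big)+(p+1)P=2\int u_t^2+(p-1)P-2\mathcal E.
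\end{equation}
We prove the monotonicity of $F$ in Subsection 2.1 and its nonnegativity in Subsection 2.2.

\subsection{Monotonicity of the functional}

We write $F(t)$ for $F(w,\log t)$.

\begin{lem}\label{lF}
We have $F(t)=A(t)-tP(t)$, where, with $y=x/t$,
\begin{equation}\label{A}
\frac{2A(t)}t=\int\Big(\big(u_t+y\cdot\nabla u+\tfrac{N-1}{2t}u\big)^2+|\nabla u|^2-(y\cdot\nabla u)^2+\frac{N^2-1}{4t^2}u^2\Big)dx\ge0.
\end{equation}
Moreover,
\begin{equation}\label{Fp}
F'(t)=-(2-\gamma)P(t),\qquad \big(t^{\gamma-2}F\big)'=-(2-\gamma)t^{\gamma-3}A(t).
\end{equation}
\end{lem}

\no{\it Proof.} Since $\frac{2p+2}{(p-1)^2}+\eta N-\eta^2=\frac{N^2-1}4$, completing the square in \eqref{F} gives
\[
F=\frac{e^{2\eta s}}2\int_B\Big((\partial_sw+\eta w)^2+|\nabla w|^2-(y\cdot\nabla w)^2+\frac{N^2-1}4w^2-\frac{2|w|^{p+1}}{p+1}\Big)dy.
\]
In the variables $(x,t)$, this is $A-tP$. We have $A\ge0$ because $|y|<1$ on the support of $u$. Expanding the square in \eqref{A} and using $2\int u\,x\cdot\nabla u=-N\int u^2$, we find
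\begin{equation}\label{Fx}
F(t)=t\mathcal E+\int u_t\Big(x\cdot\nabla u+\frac{N-1}2u\Big)dx.
\end{equation}
By \eqref{cl},
\[
\frac d{dt}\int u_t\,x\cdot\nabla u=-\frac N2\int u_t^2+\frac{N-2}2\int|\nabla u|^2-NP.
\]
Together with \eqref{vir}, this gives $F'=\mathcal E-\frac12D+(\gamma-1)P=(\gamma-2)P$. The second identity in \eqref{Fp} follows from $F+tP=A$. \fin

Since $\eta(p-1)=\gamma-2$, we have proved the identity in \eqref{dF}.

\subsection{A blow-up criterion}

We start with a rough bound, given by the test function method (see \cite{MP}). Fix $\varphi\in C_c^\infty((\frac12,3))$ with $0\le\varphi\le1$ and $\varphi=1$ on $[1,2]$. For $T\ge2$, set $\varphi_T(t)=\varphi(t/T)$.

\begin{lem}\label{lav}
For all $T\ge1$, we have $\int_1^T(D+P)\,dt\le CT$.
\end{lem}

\no{\it Proof.} Let $T\ge2$ and $k=\frac{2(p+1)}{p-1}$, so that $k-2=\frac{2k}{p+1}$ and $k\ge N+1$. Multiply \eqref{vir} by $\varphi_T^k$ and integrate by parts. By Young's inequality and \eqref{H},
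\begin{align*}
(p-1)\int\varphi_T^kP\,dt&\le CT+CT^{-2}\iint\varphi_T^{k-2}u^2\,dx\,dt\\
&\le CT+\frac{p-1}2\int\varphi_T^kP\,dt+CT^{N+1-k}.
\end{align*}
Thus $\int_T^{2T}P\le CT$. We sum over dyadic intervals and use $D=2\mathcal E+2P$. \fin

\no{\it End of the proof of Proposition \ref{pro}.} Suppose that $F(t_1)<0$ for some $t_1\ge1$. Since $t^{\gamma-2}F$ is nonincreasing and $tP\ge-F$, there is $c>0$ such that
\begin{equation}\label{low}
P(t)\ge ct^{1-\gamma}\qquad\hbox{for all }t\ge t_1.
\end{equation}
If $\gamma<1$, this contradicts Lemma \ref{lav}.

Assume now that $\gamma=1$. By \eqref{Fp} and Lemma \ref{lav}, we have $F(t)\ge-Ct$ and $(F/t)'=-A/t^2$. Hence $\int_1^\infty At^{-2}dt<\infty$, and so
\begin{equation}\label{oT}
\int_{T/2}^{3T}\frac{A(t)}t\,dt=o(T)\qquad\hbox{as }T\to\infty.
\end{equation}
We write
\[
|\nabla u|^2-u_t^2=\big(|\nabla u|^2-(y\cdot\nabla u)^2\big)+(y\cdot\nabla u+u_t)(y\cdot\nabla u-u_t).
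\]
By \eqref{A} and the Cauchy--Schwarz inequality,
\[
t^{-2}\int u^2\le C\frac At,\qquad \int\big(|\nabla u|^2-u_t^2\big)\le C\frac At+C\Big(\frac At\Big)^{1/2}D^{1/2}.
\]
We multiply the first equality in \eqref{vir} by $\varphi_T$ and integrate. Using \eqref{oT} and Lemma \ref{lav}, we get
\[
\int_T^{2T}P\,dt\le C\int_{T/2}^{3T}\Big(\frac At+\Big(\frac At\Big)^{1/2}D^{1/2}\Big)dt=o(T).
\]
This contradicts \eqref{low}.

Therefore $F\ge0$. Integrating \eqref{Fp}, we obtain $(2-\gamma)\int_1^\infty P\,dt\le F(1)$, which is \eqref{st}. \fin

\section{Proof of Theorem \ref{t1}}

We must show that a solution satisfying \eqref{H} is zero. We first gain one power of $t$ in \eqref{st}, by applying the argument of Section 2 to the conformal energy. For the use of this quantity in the defocusing case, see \cite{S1,P}.

\begin{lem}\label{lK}
We have $\int_1^\infty tP(t)\,dt<\infty$. Moreover, with $Z(t)=1+t^2P(t)$,
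\begin{equation}\label{Z}
D(t)+\int u^2+\int\big(|x|^2|\nabla u|^2-(x\cdot\nabla u)^2\big)+t^2\int_{|x|<t/2}|\nabla u|^2\le CZ(t).
\end{equation}
\end{lem}

\no{\it Proof.} Let
\[
K(t)=\int\Big((t^2+|x|^2)e+2tu_t\,x\cdot\nabla u+(N-1)tuu_t-\frac{N-1}2u^2\Big)dx.
\]
By \eqref{Fx}, $K=2tF-t^2\mathcal E+\int|x|^2e-\frac{N-1}2\int u^2$. Since $\frac d{dt}\int|x|^2e=-2\int u_t\,x\cdot\nabla u$, we obtain
\begin{equation}\label{Kp}
K'=2tF'=-2(2-\gamma)tP.
\end{equation}
Set $Su=tu_t+x\cdot\nabla u$ and
\[
K_0=\frac12\int\Big(\big(Su+(N-1)u\big)^2+|t\nabla u+xu_t|^2+|x|^2|\nabla u|^2-(x\cdot\nabla u)^2\Big)dx\ge0.
\]
Expanding the squares and using \eqref{H}, we find
\begin{equation}\label{K0}
K=K_0-\int(t^2+|x|^2)\frac{|u|^{p+1}}{p+1}dx\ge K_0-2t^2P.
\end{equation}
It follows that $(t^{\gamma-2}K)'=-(2-\gamma)t^{\gamma-3}(K+2t^2P)\le0$. If $K(t_1)<0$ for some $t_1$, then $2t^2P\ge-K\ge ct^{2-\gamma}$ for $t\ge t_1$, with $c>0$. Since $\gamma\le1$, this contradicts \eqref{st}. Hence $K\ge0$, and \eqref{Kp} yields $\int_1^\infty tP\,dt<\infty$.

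Next, $N(p-1)\le\frac{2N}{N-1}\le4$. By H\"older's inequality on the support of $u(t)$,
\begin{equation}\label{L2}
\int u^2\le C\,t^{\frac{N(p-1)}{p+1}}P^{\frac2{p+1}}\le C(t^2P)^{\frac2{p+1}}\le CZ.
\end{equation}
We also have $D=2\mathcal E+2P\le CZ$, and $K_0\le K(1)+2t^2P\le CZ$ by \eqref{Kp} and \eqref{K0}. This bounds the first three terms in \eqref{Z}, as well as $\int(Su)^2$ and $\int|t\nabla u+xu_t|^2$. The identity
\[
(t^2-|x|^2)u_t=tSu-x\cdot(t\nabla u+xu_t)
\]
then controls $tu_t$, and hence $t\nabla u$, in $L^2(|x|<t/2)$. \fin

\begin{lem}\label{lN}
We have $\int_1^\infty\|f(u(t))\|_{L^2}\,dt<\infty$.
\end{lem}

\no{\it Proof.} Let
\[
\mu=\frac{2(p-1)}{N+2-(N-2)p},\qquad\vartheta=1-\frac{N-2}2\mu.
\]
Then $0<\mu\le1$ because $N(p-1)\le4$, and $0<\vartheta\le1$ because $(N-2)p<N$. Both on the unit ball and on the half-cylinder $(0,\infty)\times\mathbb S^{N-1}$, we have
\begin{equation}\label{GN}
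\int|v|^{2p}\le C\Big(\int|v|^{p+1}\Big)^{\vartheta}\|v\|_{H^1}^{N\mu}.
\end{equation}
For $N\ge3$, this follows from the H\"older and Sobolev inequalities. For $N=2$, it is the Gagliardo--Nirenberg inequality, summed over pieces of unit length in the case of the cylinder.

Take $v(r,\omega)=u((r+\frac t2)\omega,t)$ on the half-cylinder. On its support, $dx$ is comparable to $t^{N-1}dr\,d\omega$, and \eqref{Z} gives $\|v\|_{H^1}^2\le Ct^{1-N}Z$. Thus
\[
\int_{|x|>t/2}|u|^{2p}\le Ct^{N-1}(t^{1-N}P)^\vartheta(t^{1-N}Z)^{N\mu/2}=Ct^{-(N-1)\mu}P^\vartheta Z^{N\mu/2}.
\]
Take next $v(y)=u(ty/2,t)$ on the unit ball. Then $\|v\|^2_{H^1}\le Ct^{-N}Z$, and we get the same bound on $\{|x|<t/2\}$, with the smaller factor $t^{-N\mu}$. Since $P\le t^{-2}Z$, we conclude that
\[
\|f(u(t))\|_{L^2}^2\le Ct^{-2-\mu}Z^{1+\mu}\le Ct^{-2-\mu}Z^2.
\]
The function $t^{-1-\mu/2}Z$ is integrable by Lemma \ref{lK}. \fin

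\no{\it Proof of Theorem \ref{t1}.} By Lemma \ref{lK}, there is a sequence $t_n\to\infty$ such that $t_n^2P(t_n)\to0$. By \eqref{L2}, $\|u(t_n)\|_{L^2}\to0$.

\medskip
\no - {\it The energy and the momentum vanish.} Let $\Lambda=\sqrt{-\Delta}$ and $h=\Lambda u+iu_t$, so that $\partial_th=-i\Lambda h+if(u)$. By Lemma \ref{lN}, $e^{it\Lambda}h(t)$ has a limit $h_+$ in $L^2$. Let $\Pi_\lambda$ be the projection on frequencies of modulus at most $\lambda$, and set $v(t)=e^{-it\Lambda}\Pi_\lambda h_+$. By Plancherel's formula and the Riemann--Lebesgue lemma, $\int v(t)^2dx\to0$. Hence, as $t\to\infty$,
\[
\|\Pi_\lambda\Lambda u(t)\|^2_{L^2}=\|{\rm Re}\,v(t)\|_{L^2}^2+o(1)=\tfrac12\|\Pi_\lambda h_+\|^2_{L^2}+o(1).
\]
The left-hand side is at most $\lambda^2\|u(t)\|^2_{L^2}$, which tends to zero along $t_n$. As $\lambda$ is arbitrary, $h_+=0$. Therefore $D(t_n)+P(t_n)\to0$, so the energy and the momentum are zero.

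\medskip
\no - {\it The solution vanishes.} Let $\chi\in C^\infty(\R)$ be bounded, with $\chi=1$ on $(-\infty,2]$ and $\chi'<0$ on $(2,\infty)$. For $\omega\in\mathbb S^{N-1}$, set
\[
H(t)=\int\chi(t-\omega\cdot x)\big(e+u_t\,\omega\cdot\nabla u\big)dx.
\]
When we differentiate using \eqref{cl}, the nonlinear terms cancel:
\[
H'(t)=\int\chi'(t-\omega\cdot x)\,(u_t+\omega\cdot\nabla u)^2dx\le0.
\]
By \eqref{H}, $H(1)=\mathcal E+\omega\cdot\int u_t\nabla u=0$. Since also $H(t_n)\to0$, we get $u_t+\omega\cdot\nabla u=0$ almost everywhere on $\{t-\omega\cdot x>2\}$.

Apply this to a countable dense set of directions. For almost every $(x,t)$ with $t>2$, the affine function $\omega\mapsto u_t+\omega\cdot\nabla u$ vanishes on the hemisphere $\{\omega\cdot x\le0\}$. As $N\ge2$, this forces $u_t=0$ and $\nabla u=0$. Thus $u=0$ for $t>2$, and $u\equiv0$ by uniqueness for the backward Cauchy problem. \fin

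\section{Proof of Theorem \ref{t2}}

From now on, $N=3$ and $2<p<3$. We set $\gamma=p-1$, $\nu=p-2\in(0,1)$ and $\langle\xi\rangle=1+|\xi|$. Let $m$ be the smallest integer such that $M:=m\nu\ge1$. Then
\begin{equation}\label{M}
1\le M<\gamma\le M+\nu,\qquad M\gamma>1,\qquad Mp>2.
\end{equation}
Let $\xi=t-|x|$, $\zeta=t+|x|$ and $u=c_p\,\psi(\xi,\zeta)/|x|$, where $(2c_p)^\gamma=4\nu$. For radial solutions, equation \eqref{eq} becomes
\begin{equation}\label{rad}
\partial_\xi\partial_\zeta\psi=\nu(\zeta-\xi)^{-\gamma}f(\psi)\quad\hbox{for }\xi<\zeta,\qquad\psi(\zeta,\zeta)=0.
\end{equation}
On the set $\Omega=\{\zeta\ge R,\ -L\le\xi\le\zeta\}$, with $L$ and $R$ to be chosen, we will find $\psi$ and a profile $G$ such that
\begin{equation}\label{int}
\psi(\xi,\zeta)=G(\xi)-\nu\int_{-L}^\xi\!\int_\zeta^\infty\frac{f(\psi(\xi',\zeta'))}{(\zeta'-\xi')^\gamma}\,d\zeta'd\xi',\qquad\psi(\zeta,\zeta)=0.
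\end{equation}
For $\zeta\gg|\xi|$, equation \eqref{rad} is close to the model $\partial_\xi\partial_X\Psi=-f(\Psi)$, where $X=\zeta^{-\nu}$. In general, an outgoing pulse leaves behind it an incoming wave of size $X$. Our aim is to reduce this wave to size $X^m=\zeta^{-M}$, which is small enough to be treated perturbatively. We study the model in Subsections 4.1 and 4.2, and solve \eqref{int} in Subsection 4.3.

\subsection{Pulses with a small wake}

A \emph{pulse} is a Lipschitz function $Q$ on an interval $[\xi_0,\xi_1]$ which vanishes at both ends. For small $X\ge0$, the equation
\begin{equation}\label{mod}
\Psi(\xi,X)=Q(\xi)-\int_{\xi_0}^\xi\!\int_0^Xf(\Psi),\qquad\xi_0\le\xi\le\xi_1,
\end{equation}
has a unique continuous solution, by the contraction principle. We call $W_Q(X)=\Psi(\xi_1,X)$ the \emph{wake} of $Q$. It is unchanged when $Q$ is translated. Since $f$ is odd, $W_{-Q}=-W_Q$.

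The next lemma uses the Prouhet--Thue--Morse recursion \cite{AS}. Similar concatenations are used to cancel errors to high order in quantum control \cite{KL}.

\begin{lem}\label{lTM}
For every $k\ge0$, any pulse $Q$ can be extended to the left into a pulse $Q_k$ such that $W_{Q_k}(X)=O(X^{k+1})$.
\end{lem}

\no{\it Proof.} Take $Q_0=Q$. Given $Q_k$ on $[\xi_0,\xi_1]$, define $Q_{k+1}$ by placing a translate of $-Q_k$ immediately to its left. Let $\Psi_k$ and $\Psi_{k+1}$ be the corresponding solutions of \eqref{mod}. Then $\Psi_{k+1}(\xi_0,X)=-W_{Q_k}(X)$, so that for $\xi\in[\xi_0,\xi_1]$,
\[
\Psi_{k+1}-\Psi_k=-W_{Q_k}(X)-\int_{\xi_0}^\xi\!\int_0^X\big(f(\Psi_{k+1})-f(\Psi_k)\big).
\]
By Gronwall's lemma in $X$, we have $\sup_\xi|\Psi_{k+1}-\Psi_k|=O(X^{k+1})$. The double integral is therefore $O(X^{k+2})$. Taking $\xi=\xi_1$ gives $W_{Q_{k+1}}=O(X^{k+2})$. \fin

\subsection{Nonnegative tails}

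The remaining wake is reflected at the origin and creates a wake of its own. We will arrange for the reflected wave to be positive. Its wake is then analytic in $X$, and finitely many parameters suffice to compensate for it.

A \emph{tail} is a continuous function $G$ on $[\xi_0,\infty)$, with $-1\le\xi_0\le0$, such that
\[
0\le G(\xi)\le12\langle\xi\rangle^{-M},\qquad G(\xi')\le12\,G(\xi)\quad\hbox{for }\xi'\ge\xi.
\]

\begin{lem}\label{ltail}
There is $X_1=X_1(p)>0$ with the following property. For each tail $G$, there is a unique continuous function $\Psi_G$ on $[\xi_0,\infty)\times\{X\in\mathbb C,\ |X|<X_1\}$, holomorphic in $X$, such that
\begin{equation}\label{tail}
\Psi_G(\xi,X)=G(\xi)+\int_\xi^\infty\!\!\int_0^X\Psi_G^{\,p},\qquad|\Psi_G-G|\le\frac G2.
\end{equation}
It is real and nonnegative for real $X$, and $\|\Psi_G-\Psi_{\tilde G}\|_\infty\le2\|G-\tilde G\|_\infty$.
\end{lem}

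\no{\it Proof.} Functions such that $|\Psi-G|\le G/2$ take values in the closed convex sector $|\arg z|\le\pi/6$. There, $|z^p-\tilde z^p|\le p\max(|z|,|\tilde z|)^\gamma|z-\tilde z|$. Since $\langle\xi\rangle^{-M\gamma}$ is integrable, we have $\int_\xi^\infty G^p\le CG(\xi)$. For small $X_1$, the right-hand side of the equation in \eqref{tail} thus preserves the constraint and is a $\frac12$-contraction for the uniform norm. The same estimate applies to two different tails and gives the last inequality. The iterates starting from $G$ are real for real $X$. \fin

The functions $(p-j)(1-\sigma)^{p-j-1}$, $0\le j<m$, are linearly independent on $(-1,0)$. We may therefore choose $\chi_0,\dots,\chi_{m-1}\in C_c^\infty((-1,0))$ such that
\[
\int_{-1}^0(p-j)(1-\sigma)^{p-j-1}\chi_i(\sigma)\,d\sigma=\delta_{ij}.
\]
For $b\in\R^m$, let $\Gamma_b(\sigma)=1-\sigma+\sum_ib_i\chi_i(\sigma)$. We take $|b|\le\beta$, with $\beta$ so small that $\frac12\le\Gamma_b\le3$ on $[-1,0]$. For $0<\eps<1$, we define a tail by
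\[
G_b(\xi)=\Gamma_b(\xi/\eps)\ \hbox{ on }[-\eps,0],\qquad G_b(\xi)=\max(1-\xi,0)\ \hbox{ on }[0,\infty).
\]
For a tail $G$ on $[-\eps,\infty)$, let $J(G)=(J_1(G),\dots,J_m(G))$ be the coefficients of $X,\dots,X^m$ in the Taylor series of $\Psi_G(-\eps,X)$. By Lemma \ref{ltail} and Cauchy's estimates, $J$ is Lipschitz for the uniform norm.

\begin{lem}\label{lJ}
One can choose $\beta$, $\eps$ and an invertible matrix $\mathsf A$ so that
\[
\big|b-\mathsf A^{-1}\big(J(G_b)-J(G_0)\big)\big|\le\beta/2\qquad\hbox{for all }|b|\le\beta.
\]
\end{lem}

\no{\it Proof.} The function $h(X)=\Psi_{G_b}(0,X)-1$ depends neither on $b$ nor on $\eps$. It satisfies $h(0)=0$ and $h'(0)=\frac1{p+1}$. We work on a fixed complex disc where $|h|\le\frac14$. By \eqref{tail}, $\Psi_{G_b}=G_b+h+O(\eps)$ on $[-\eps,0]$. Inserting this in \eqref{tail} and expanding $(\Gamma_b+h)^p$, we obtain, uniformly in $b$ and $X$,
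\[
\Psi_{G_b}(-\eps,X)=2+h(X)+\eps\sum_{j\ge0}\binom pjI_j(b)\int_0^Xh^j+O(\eps^2),\qquad I_j(b)=\int_{-1}^0\Gamma_b^{\,p-j}d\sigma.
\]
The function $\int_0^Xh^j$ vanishes exactly to order $j+1$, and $\binom pj\ne0$ because $p$ is not an integer. Set $I=(I_0,\dots,I_{m-1})$. By Cauchy's estimates,
\[
J(G_b)-J(G_0)=\eps\,\mathsf T\big(I(b)-I(0)\big)+O(\eps^2),
\]
where $\mathsf T$ is a fixed invertible triangular matrix. By the choice of the $\chi_i$, we have $I(b)-I(0)=b+O(|b|^2)$. It suffices to take $\beta$ small, then $\eps$ small, and $\mathsf A=\eps\mathsf T$. \fin

\subsection{Construction of the solution}

\no - {\it The profile.} Fix $\beta$, $\eps$ and $\mathsf A$ as in Lemma \ref{lJ}. Let $Q$ be the pulse on $[-1,1]$ which is affine on $[-1,-\eps]$ and equal to $G_0$ on $[-\eps,1]$. Let $Q_m$ be its extension from Lemma \ref{lTM}, defined on an interval $[-L,1]$, and let $\Psi^-$ be the corresponding solution of \eqref{mod}. On $[-\eps,1]$, we have
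\[
\Psi^-=G_0+W_{Q_m}+\int_\xi^1\!\int_0^Xf(\Psi^-),\qquad\Psi_{G_0}=G_0+\int_\xi^1\!\int_0^Xf(\Psi_{G_0}).
\]
Gronwall's lemma gives
\begin{equation}\label{match}
\Psi^-(-\eps,X)=\Psi_{G_0}(-\eps,X)+O(X^{m+1}).
\end{equation}

Let $0<\delta<1$ and $R\ge2L+2$. Our parameters range over the closed convex set
\[
\mathcal C=\{(b,g)\in\R^m\times C_0([R,\infty)):\ |b|\le\beta,\ \|g\|_\infty\le\tfrac12\},
\]
where $C_0$ denotes the continuous functions which tend to zero at infinity. We extend $g$ continuously, so that it vanishes for $\xi\le R-1$ and is affine on $[R-1,R]$. We then set
\[
G(\xi)=\left\{\begin{array}{ll}
Q_m(\xi),&-L\le\xi\le-\eps,\\
\Gamma_b(\xi/\eps),&-\eps\le\xi\le0,\\
(1+g(\xi))\max\big(1-\xi,\ \delta\min(1,\xi^{-M})\big),&\xi>0.
\end{array}\right.
\]
This function is continuous, and Lipschitz on $[-L,R]$. Its restriction to $[-\eps,\infty)$ is a tail, at uniform distance at most $2\delta$ from $G_b$. Let $e_m=(0,\dots,0,1)$ and
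\[
\hat b=b-\mathsf A^{-1}\big(J(G)-J(G_0)-\delta e_m\big).
\]
By Lemma \ref{lJ}, we may fix $\delta$, independently of $R$, so that $|\hat b|\le\beta$ on $\mathcal C$. From now on $R$ is large, and constants are independent of $R$ and of $(b,g)$.

\medskip
\no - {\it An approximate solution.} On $\Omega$, define $\psi_0(\xi,\zeta)=\Psi^-(\xi,\zeta^{-\nu})$ for $\xi\le-\eps$, and $\psi_0(\xi,\zeta)=\Psi_G(\xi,\zeta^{-\nu})$ for $\xi>-\eps$. Then $|\psi_0|\le C\langle\xi\rangle^{-M}$. By \eqref{mod} and \eqref{tail},
\begin{equation}\label{psi0}
\psi_0(\xi,\zeta)=G(\xi)-\nu\int_{-L}^\xi\!\int_\zeta^\infty\frac{f(\psi_0)}{(\zeta')^\gamma}\,d\zeta'd\xi'+{\bf 1}_{\xi>-\eps}\,q(\zeta^{-\nu}),
\end{equation}
where $q(X)=\Psi_G(-\eps,X)-\Psi^-(-\eps,X)$ is the jump at $\xi=-\eps$. We introduce
\[
\tilde q(X)=q(X)-\sum_{i=1}^m\big(J_i(G)-J_i(G_0)\big)X^i+\delta X^m.
\]
Note that $\tilde q=q$ if $\hat b=b$. By \eqref{match}, $\tilde q(X)=\delta X^m+O(X^{m+1})$. By \eqref{tail}, $|\psi_0(\zeta,\zeta)-G(\zeta)|\le C\zeta^{1-Mp-\nu}$. In view of \eqref{M}, these two facts give
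\begin{equation}\label{q}
\tilde q(\zeta^{-\nu})=\delta\zeta^{-M}+O(\zeta^{-\gamma}),\qquad\psi_0(\zeta,\zeta)=G(\zeta)+O(\zeta^{-\gamma}).
\end{equation}

\medskip
\no - {\it The correction.} We solve
\begin{equation}\label{phi}
\phi=-{\bf 1}_{\xi>-\eps}\,\tilde q(\zeta^{-\nu})-\mathcal R\phi,\qquad
\mathcal R\phi=\nu\int_{-L}^\xi\!\int_\zeta^\infty\Big(\frac{f(\psi_0+\phi)}{(\zeta'-\xi')^\gamma}-\frac{f(\psi_0)}{(\zeta')^\gamma}\Big)d\zeta'd\xi',
\end{equation}
among Borel functions on $\Omega$ such that $\|\phi\|_*:=\sup_\Omega\zeta^M|\phi|\le2$. For such functions, $|\psi_0+\phi|\le C\langle\xi\rangle^{-M}$. Splitting the integrals at $\xi=\zeta/2$ and using \eqref{M}, we have
\begin{align*}
\int_{-L}^\zeta(\zeta-\xi)^{-\nu}\langle\xi\rangle^{-M\gamma}d\xi&\le C\zeta^{-\nu},\\
\int_{-L}^\zeta\big|(\zeta-\xi)^{-\nu}-\zeta^{-\nu}\big|\langle\xi\rangle^{-Mp}d\xi&\le C\zeta^{-\gamma}.
\end{align*}
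Integrating first in $\zeta'$ in \eqref{phi}, we deduce from these bounds that
\begin{equation}\label{R}
|\mathcal R\phi-\mathcal R\tilde\phi|\le C\zeta^{-M-\nu}\|\phi-\tilde\phi\|_*,\qquad|\mathcal R\phi|\le C\zeta^{-\gamma}.
\end{equation}
Since $\gamma>M$, estimates \eqref{q} and \eqref{R} show that, for large $R$, the right-hand side of \eqref{phi} is a $\frac12$-contraction of the ball $\|\phi\|_*\le2$. Let $\phi$ be its fixed point, and let $\psi=\psi_0+\phi$.

For a fixed argument $\phi$, the right-hand side of \eqref{phi} depends continuously on $(b,g)$ in the uniform norm, by Lemma \ref{ltail}. It equals $-{\bf 1}_{\xi>-\eps}\,\delta\zeta^{-M}+O(\zeta^{-\gamma})$ uniformly on $\mathcal C$, so it is also continuous for $\|\cdot\|_*$. The fixed point therefore depends continuously on $(b,g)$ in this norm.

\medskip
\no - {\it The condition at the origin.} For $\zeta\ge R$, set $\hat g(\zeta)=g(\zeta)-\delta^{-1}\zeta^M\psi(\zeta,\zeta)$. Since $G(\zeta)=\delta\zeta^{-M}(1+g(\zeta))$, we have
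\[
\hat g(\zeta)=-\delta^{-1}\zeta^M\Big[\big(\psi_0(\zeta,\zeta)-G(\zeta)\big)+\big(\delta\zeta^{-M}-\tilde q(\zeta^{-\nu})\big)-\mathcal R\phi(\zeta,\zeta)\Big].
\]
By \eqref{q} and \eqref{R}, $|\hat g(\zeta)|\le C\zeta^{M-\gamma}$. We fix $R$ so large that $\|\hat g\|_\infty\le\frac12$.

On compact intervals, the first two terms in the bracket are Lipschitz in $\zeta$, by \eqref{mod} and \eqref{tail}. The third is H\"older continuous with exponent $1-\nu$, because the integrand in \eqref{phi} is bounded by $C(\zeta'-\xi')^{-\gamma}$. These bounds are uniform on $\mathcal C$. By Ascoli's theorem and the uniform decay of $\hat g$, the continuous map $(b,g)\mapsto(\hat b,\hat g)$ sends $\mathcal C$ into a compact subset of $\mathcal C$. By Schauder's theorem, it has a fixed point.

At this point, $\tilde q=q$ and $\psi(\zeta,\zeta)=0$. Adding \eqref{psi0} and \eqref{phi}, we see that $\psi$ solves \eqref{int}. In particular, $\psi$ is bounded and continuous on $\Omega$.

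\medskip
\no - {\it Regularity.} Write \eqref{int} as $\psi=G-\mathcal N$, and let $\rho=\zeta-\xi$. Suppose that $|\psi|\le C\min(1,\rho^\theta)$ on $\Omega$, which holds for $\theta=0$. Then
\begin{equation}\label{dN}
|\partial_\xi\mathcal N|+|\partial_\zeta\mathcal N|\le C\int_\rho^\infty\tau^{-\gamma}\min(1,\tau^{p\theta})\,d\tau.
\end{equation}
If $p\theta<\nu$, the right-hand side is at most $C\rho^{p\theta-\nu}$. Let $\bar\xi=\max(\xi,R)$, and integrate along the broken line through $(\bar\xi,\bar\xi)$, $(\bar\xi,\zeta)$ and $(\xi,\zeta)$. Since $\psi(\bar\xi,\bar\xi)=0$ and $G$ is Lipschitz on $[-L,R]$, we get
\[
|\psi|\le C\rho+C\rho^{1-\nu+p\theta}.
\]
Hence $\theta$ may be replaced by any number in $[0,\theta+1-\nu]$. After finitely many steps we reach $p\theta>\nu$, and \eqref{dN} shows that $\mathcal N$ is Lipschitz on $\Omega$. As $G(\xi)=\mathcal N(\xi,\xi)$ for $\xi\ge R$, the functions $G$ and $\psi$ are Lipschitz too, and $|\psi|\le C\rho$.

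\medskip
\no - {\it Conclusion.} Since $\psi(-L,\zeta)=0$, we may extend $\psi$ by zero for $\xi<-L$, and it still solves \eqref{rad}. For $t\ge R$, the function $u=c_p\psi(t-|x|,t+|x|)/|x|$ is bounded, is supported in $\{|x|\le t+L\}$, and satisfies $|\nabla_{x,t}u|\le C/|x|$. It solves the equation in the sense of distributions for $x\ne0$. It also does so across $x=0$, since the boundary terms on a sphere of radius $r$ are $O(r)$.

Locally in time, $(u,\partial_tu)$ is bounded in $H^1\times L^2$ and $f(u)$ is bounded in $L^2$. By the linear theory, $(u,\partial_tu)\in C([R,\infty),H^1\times L^2)$. Finally, $u$ is not zero, because $\psi(0,\zeta)\to G(0)=1$ as $\zeta\to\infty$. A translation in time completes the proof of Theorem \ref{t2}. \fin

\begin{thebibliography}{99}

\bibitem{AS} J.-P. Allouche and J. Shallit, The ubiquitous Prouhet--Thue--Morse sequence, in {\it Sequences and their Applications}, Springer, 1999, 1--16.

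\bibitem{AM} C. Antonini and F. Merle, Optimal bounds on positive blow-up solutions for a semilinear wave equation, {\it Int. Math. Res. Not.} (2001), 1141--1167.

\bibitem{B} M. Balabane, Non-existence de solutions globales pour des \'equations des ondes non lin\'eaires \`a donn\'ees de Cauchy petites, {\it C. R. Acad. Sci. Paris S\'er. I} 301 (1985), 569--572.

\bibitem{GLS} V. Georgiev, H. Lindblad and C. D. Sogge, Weighted Strichartz estimates and global existence for semilinear wave equations, {\it Amer. J. Math.} 119 (1997), 1291--1319.

\bibitem{G1} R. T. Glassey, On the asymptotic behavior of nonlinear wave equations, {\it Trans. Amer. Math. Soc.} 182 (1973), 187--200.

\bibitem{G2} R. T. Glassey, Finite-time blow-up for solutions of nonlinear wave equations, {\it Math. Z.} 177 (1981), 323--340.

\bibitem{HZ} M. A. Hamza and H. Zaag, Blow-up results for semilinear wave equations in the super-conformal case, {\it Discrete Contin. Dyn. Syst. Ser. B} 18 (2013), 2315--2329.

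\bibitem{J} F. John, Blow-up of solutions of nonlinear wave equations in three space dimensions, {\it Manuscripta Math.} 28 (1979), 235--268.

\bibitem{Ka} T. Kato, Blow-up of solutions of some nonlinear hyperbolic equations, {\it Comm. Pure Appl. Math.} 33 (1980), 501--505.

\bibitem{Ke} J. B. Keller, On solutions of nonlinear wave equations, {\it Comm. Pure Appl. Math.} 10 (1957), 523--530.

\bibitem{KL} K. Khodjasteh and D. A. Lidar, Fault-tolerant quantum dynamical decoupling, {\it Phys. Rev. Lett.} 95 (2005), 180501.

\bibitem{KSV} R. Killip, B. Stovall and M. Vi\c san, Blowup behaviour for the nonlinear Klein--Gordon equation, {\it Math. Ann.} 358 (2014), 289--350.

\bibitem{L} H. A. Levine, Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$, {\it Trans. Amer. Math. Soc.} 192 (1974), 1--21.

\bibitem{MZ} F. Merle and H. Zaag, Determination of the blow-up rate for the semilinear wave equation, {\it Amer. J. Math.} 125 (2003), 1147--1164.

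\bibitem{MP} E. Mitidieri and S. I. Pohozaev, A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities, {\it Proc. Steklov Inst. Math.} 234 (2001).

\bibitem{P} H. Pecher, Decay of solutions of nonlinear wave equations in three space dimensions, {\it J. Funct. Anal.} 46 (1982), 221--229.

\bibitem{Sc} J. Schaeffer, The equation $u_{tt}-\Delta u=|u|^p$ for the critical value of $p$, {\it Proc. Roy. Soc. Edinburgh Sect. A} 101 (1985), 31--44.

\bibitem{Si} T. C. Sideris, Nonexistence of global solutions to semilinear wave equations in high dimensions, {\it J. Differential Equations} 52 (1984), 378--406.

\bibitem{S1} W. A. Strauss, Decay and asymptotics for $\Box u=F(u)$, {\it J. Funct. Anal.} 2 (1968), 409--457.

\bibitem{S2} W. A. Strauss, Nonlinear scattering theory at low energy, {\it J. Funct. Anal.} 41 (1981), 110--133.

\bibitem{YZ} B. Yordanov and Q. S. Zhang, Finite time blow up for critical wave equations in high dimensions, {\it J. Funct. Anal.} 231 (2006), 361--374.

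\bibitem{Z} H. Zaag, Soliton resolution at blow-up for the subconformal nonlinear wave equation, arXiv:2609.17245 (2026).

\bibitem{Zh} Y. Zhou, Blow up of solutions to semilinear wave equations with critical exponent in high dimensions, {\it Chin. Ann. Math. Ser. B} 28 (2007), 205--212.

\end{thebibliography}

\end{document}
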